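\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Un}{U}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title[Arithmetic monodromy and configuration spaces]{Arithmetic monodromy on the twisted homology of configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

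\begin{document}
\begin{abstract}
Let $\Sigma$ be a compact oriented surface of genus $g$ with connected boundary. Its mapping class group acts projectively on the middle homology of the space of $n$-point subsets of $\Sigma$, with coefficients in the Schr\"odinger local system of odd level $r$. We prove that for $g\ge 8(n+1)^2$ and every prime $r>2g+2n$, the image is an arithmetic subgroup of the projective unitary group of the intersection form. At the other odd levels this holds for the constituent spanned by products of circles.

We prove the same for the Lawrence representations of braid groups at roots of unity, among them the Lawrence--Krammer--Bigelow representation, when there are enough strands. This extends Venkataramana's theorem on the Burau representation to any number of points. In the surface case, every term of the Johnson filtration has an image of finite index, whereas with constant coefficients the $n$th term acts trivially. We also find that the mapping class group of every closed surface of genus $\ge 72$ maps onto an arithmetic lattice in a projective unitary group.
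\end{abstract}
\maketitle

\section{Introduction}
Let $\Sigma$ be a compact oriented surface with one boundary component, possibly with punctures, and let $C_n(\Sigma)$ be the space of its $n$-element subsets. The mapping class group $\Mod(\Sigma)$, in which the boundary is fixed pointwise, acts on the homology of $C_n(\Sigma)$ and of its ordered version. With constant coefficients the $n$th Johnson group acts trivially \cite{mo,bmw,ls}. The Torelli group is then seen only through a nilpotent quotient, and the problem is to decide how much of that quotient survives.

Here we let a root of unity act when two points are exchanged. The resulting representations include specializations of the one which shows that braid groups are linear, and they underlie the non-semisimple quantum representations of mapping class groups. We determine their image up to finite index when the surface is large compared with $n$.

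There are two families of local systems $W$ on $C_n(\Sigma)$ to consider. In both, a positive half twist of two neighboring points acts by a root of unity $\tau$ with $\tau^2\ne1$.

\begin{enumerate}
\item[(P)] \emph{The planar case.} Here $\Sigma$ is a disk with $m$ punctures and $\Mod(\Sigma)$ is the braid group $B_m$. The system $W$ has rank one, and a point going around a puncture acts by a root of unity $q$ of order $d\ge2$.

\item[(S)] \emph{The surface case.} Here $\Sigma$ has genus $g$ and no punctures. Its Heisenberg group is $\ZZ\times H_1(\Sigma)$ with product $(k,a)(l,b)=(k+l+a\cdot b,a+b)$. There is a homomorphism from $\pi_1C_n(\Sigma)$ to this group which lifts the homology class of a braid and takes a half twist to $(1,0)$. Mapping classes act compatibly on the target and fix its center \cite{bps}. (For $n=1$, keep a second point on the boundary.) Let $r\ge3$ be odd. The reduction of the Heisenberg group modulo $r$ has a unique irreducible representation in which $(1,0)$ acts by a given primitive $r$th root of unity. This is the Schr\"odinger representation, of dimension $r^g$. We take for $W$ the associated local system or its product with the sign character, and we put $q:=\tau^2$ and $m:=g$.
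\end{enumerate}

Call a once-punctured disk in case (P), or a one-holed torus in case (S), a \emph{piece}. Then $\Sigma$ is a boundary connected sum of $m$ pieces. A point going around a piece which contains no other point acts by the scalar $q$. (In case (S) this is the source of the relation $\tau^{2(n+g-1)}=1$ on a closed surface, see \cite{bgg}.)

The system $W$ is unitary and absolutely irreducible, has finite monodromy, and is defined over the integers of the cyclotomic field $K:=\QQ(\tau,q)$. Every mapping class lifts to $W$, uniquely up to a scalar. So $\Mod(\Sigma)$ acts projectively on $H_n(C_n(\Sigma);W)$, by similitudes of the intersection form. In case (P) we take the lift which is the identity over the boundary and get a linear action. This is Lawrence's representation \cite{la}. For $n=1$ it is the Burau representation and for $n=2$ that of Lawrence--Krammer--Bigelow.

The following cycles will be used throughout.

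\begin{example}\label{ex:tori}
In case (P), let $\ell_1,\dots,\ell_n$ bound disjoint disks with $d$ punctures each. Then $W$ is trivial on the torus $\ell_1\times\cdots\times\ell_n\subset C_n(\Sigma)$. In case (S), let $\ell_1,\dots,\ell_n$ be disjoint simple closed curves with connected complement. The flat sections of $W$ over their product form a space of dimension $r^{g-n}$. In either case a flat section makes the product a twisted $n$-cycle, whose class we call a \emph{torus}. A torus is isotropic, because it can be pushed off itself.
\end{example}

Let $V_n$ be the span of all tori modulo the radical of the intersection form on that span. It is a nondegenerate hermitian space over $K$. Away from the familiar resonances it is the entire homology group.

\begin{proposition}\label{prop:span}
In case (P) assume that $m>2n(d+1)$. In case (S) assume that $g\ge 2n+4$ and that $r\ge5$ is prime. If
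\[
\theta_k:=(q^m\tau^{2n-k-1})^k\ne1\qquad(1\le k\le n),
\]
then $V_n$ is the quotient of $H_n(C_n(\Sigma);W)$ by its radical. This radical is zero if moreover $\tau^{k(k-1)}\ne1$ for $2\le k\le n$ and, in case (P), $q^k\tau^{k(k-1)}\ne1$ for $1\le k\le n$.
\end{proposition}

In case (S) the conditions on $\theta_k$ and $\tau$ hold for every prime $r>2g+2n$. The two main theorems do not need them. A subgroup of $\Un(V_n)$, or of the group $\PU(V_n)$ of projective similitudes, is \emph{arithmetic} if it is commensurable with (the image of) the stabilizer in $\SU(V_n)$ of a lattice.

\begin{theorem}\label{thm:planar}
In case (P), let $n\ge2$ and $m>2n(d+1)$. Then the image of $B_m$ in $\Un(V_n)$ is arithmetic.
\end{theorem}

In positive genus the bound does not depend on the root of unity.

\begin{theorem}\label{thm:surface}
In case (S), let $n\ge1$ and $g\ge8(n+1)^2$. Then for every odd $r\ge3$ the image of $\Mod(\Sigma)$ in $\PU(V_n)$ is arithmetic.
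\end{theorem}

In both theorems we show that the mapping classes which act trivially on $V_1,\dots,V_{n-1}$ already have an image of finite index. So in case (S) the image in $\PU(V_1)\times\cdots\times\PU(V_n)$ is arithmetic as well. In Moriyama's untwisted theory each additional point contributes an abelian quotient of the Johnson filtration. Here it contributes a lattice of higher rank, and the Johnson filtration behaves accordingly.

\begin{corollary}\label{cor:johnson}
Under the hypotheses of Theorem \ref{thm:surface}, the image of every Johnson group $J^k\Mod(\Sigma)$ has finite index in that of $\Mod(\Sigma)$.
\end{corollary}

Since $W$ is invariant under all mapping classes, we need not pass to a subgroup of finite index. This remains so for closed surfaces.

\begin{corollary}\label{cor:closed}
Let $X$ be a closed oriented surface of genus $g\ge8(n+1)^2$ and let $r\ge3$ be an odd divisor of $g+n-1$. Then $\Mod(X)$ maps onto an arithmetic subgroup of $\PU(V_n)$. Such $n$ and $r$ exist for every $g\ge72$.
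\end{corollary}

The main step is to find mapping classes which differ from the identity by an operator of rank two on the homology of $n$ points. Dehn twists are too large for this, since they move one point while the others remain arbitrary. We use a Brunnian braid whose $2n$ strands are groups of holes with trivial total monodromy. It can act only by taking one point from each of $n$ groups and delivering one point to each of the other $n$. For a suitable braid the coefficient of this process is nonzero, precisely because $\tau^2\ne1$.

In case (S) we cut along $g$ curves, after which $W$ splits into $r^g$ systems of rank one. For large $r$ most of these have no groups of holes with trivial monodromy. We construct mapping classes which act trivially for all of these systems but one.

Our bounds are not meant to be sharp. The method gives nothing when $n$ is large compared with the surface, and so it does not decide whether the sum of these representations over all $n$ is faithful.

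\subsection*{Related work}
The action on untwisted homology was related to the Johnson filtration by Moriyama \cite{mo} and by Bianchi--Miller--Wilson \cite{bmw}. Looijenga--Stavrou \cite{ls}, whose paper prompted this one, treated any number of punctures and showed that the kernel can exceed the Johnson group. These kernels are studied further by Stavrou \cite{st} and Dupont--Hain \cite{dh}.

For generic parameters and $n=2$, the representation in case (P) is faithful by Bigelow \cite{bi} and Krammer \cite{kr}, and Zariski dense by Marin \cite{marin}. Case (S) was introduced by Blanchet--Palmer--Shaukat \cite{bps}. De Renzi--Martel \cite{drm} recovered from it the quantum representations attached to the small quantum group of $\mathfrak{sl}_2$, and Detcherry--Martel \cite{dm} studied kernels by means of the intersection pairing. For density theorems on Jones and semisimple quantum representations, see \cite{ku,dgs}.

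The arithmeticity theorems that we know of concern a single moving point. For the Burau representation they are due to A'Campo \cite{ac} when $d=2$ and to Venkataramana \cite{v14} when $d\ge3$ and $m>2d$; see also McMullen \cite{mc}. For the homology of various finite covers of surfaces they are due to Looijenga \cite{lo}, Grunewald--Larsen--Lubotzky--Malestein \cite{gllm} and Salter--Tshishiku \cite{sat}. We borrow from \cite{v14} both the plan of producing two opposite horospherical subgroups and the use of $d$ punctures as a source of unipotent elements. Pushing subsurfaces with trivial boundary monodromy also appears in the work of Church--Farb \cite{cf} on the Magnus kernel.

\subsubsection*{Notational conventions}
We write $H^{cl}$ for homology with closed support and $S^\circ$ for the interior of a surface $S$. In odd degree we multiply the intersection pairing by a fixed nonzero imaginary element of $K$, so that it is always hermitian. It is linear in the first variable. We put
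\[
u^*:=\la\,\cdot\,,u\ra,\qquad u\wedge v:=uv^*-vu^*,
\]
and $\lambda u\wedge v$ means $(\lambda u)\wedge v=u\wedge(\bar\lambda v)$. The commutator of two group elements is $[f,h]=fhf^{-1}h^{-1}$. A lift of a homeomorphism to a local system is \emph{normalized} if it is the identity over the configurations in the outer boundary.

\tableofcontents

\section{Two basic tools}

\subsection{Products of arcs}
Let $S$ be a compact connected oriented surface, possibly with punctures, and let $C_k(S)$ carry a unitary local system. Let $I\subset\p S$ be a nonempty finite union of open intervals with disjoint closures. Put $U:=S^\circ\cup I$ and
\[
M_k(S,I):=H_k(C_k(U),\p C_k(U)),
\]
with twisted coefficients. Any $k$ disjoint arcs with ends on $I$, together with a flat section over their product, define a class in this group. We call it an \emph{arc product}. A \emph{spine} is a finite set of disjoint arcs with ends on $I$ whose union with $I$ is a deformation retract of $S$. The next lemma is a form of a well-known argument, see \cite{bi04,bps}.

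\begin{lemma}\label{lem:arcs}
The arc products made of parallel copies of the arcs of a spine span $M_k(S,I)$.
\end{lemma}
\begin{proof}
Each arc of the spine has a dual arc, properly embedded in $S^\circ$, which crosses it once and misses the others. The union $G$ of the dual arcs cuts $U$ into closed half planes, one for each interval of $I$. The space of $j\ge1$ points in a closed half plane is a product with $[0,\infty)$, the factor being the least height. It therefore has no closed support homology, whatever the coefficients. Filtering by the number of points off $G$ gives $H_k^{cl}(C_k(U))=H_k^{cl}(C_k(G))$.

By Lefschetz duality, $M_k(S,I)$ is dual to this group. Now $C_k(G)$ is a disjoint union of open $k$-cells. Each cell is met transversally in one point by one of our products, and that product meets no other cell.
\end{proof}

Suppose $I^-$ and $I^+$ are two such unions with disjoint closures. A relative cycle for $I^-$ defines a cycle with closed support in $C_k(S^\circ\cup I^+)$. This gives a pairing between $M_k(S,I^-)$ and $M_k(S,I^+)$. For arc products in general position it is a sum over their common configurations. The group $H_k(C_k(S))$ maps to both sides, and the pairing restricts to its intersection form.

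\subsection{A criterion for arithmeticity}
Let $e,f,u,v$ be isotropic vectors, all of whose products vanish except possibly that of $u$ and $v$. For $X=e\wedge u$ and $Y=v\wedge f$ we have $X^2=Y^2=0$, $XY=\la v,u\ra ef^*$, $YX=\la u,v\ra fe^*$, and all longer products vanish. Hence
\begin{equation}\label{eq:comm}
[1+e\wedge u,\;1+v\wedge f]=1+\la v,u\ra e\wedge f .
\end{equation}

Now let $V$ be a nondegenerate hermitian space over $K$ and let $\Gamma\subset\Un(V)$ preserve a lattice. Write $\Ncal$ for the set of nilpotent operators $X$ such that $\exp(pX)\in\Gamma$ for some integer $p>0$. If finitely many elements of $\Ncal$ strictly lower a common flag, then $\Ncal$ contains the Lie algebra over $\QQ$ which they generate. Indeed, by Malcev's theory their suitable exponentials generate a lattice in the corresponding unipotent $\QQ$-group, and every rational point of that group has a power in this lattice.

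A \emph{hyperbolic pair} $H=(e,e')$ consists of two isotropic vectors with $\la e,e'\ra\ne0$. We also write $H$ for their span, and we put
\[
Q(H):=H\oplus\{v\in H^\perp:\ \lambda e\wedge v\in\Ncal\text{ and }\lambda e'\wedge v\in\Ncal\text{ for all }\lambda\in K\}.
\]
The operators $e\wedge v$ with $v\perp e$ lower the flag $0\subset Ke\subset e^\perp\subset V$, so $Q(H)$ is a $K$-subspace. It depends only on the lines $Ke$ and $Ke'$. A similitude $h$ which normalizes $\Gamma$ satisfies $hQ(H)=Q(hH)$.

We shall use the theorem of Raghunathan \cite{ra} and Venkataramana \cite{v94}, in the form recalled in \cite{v14}. \emph{Let $G$ be an absolutely almost simple group over a number field $F$, of $F$-rank at least two, and let $U^\pm$ be the unipotent radicals of two opposite proper parabolic $F$-subgroups. A subgroup of $G(\mathcal O_F)$ which meets both $U^\pm(\mathcal O_F)$ in subgroups of finite index has finite index.}

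\begin{lemma}\label{lem:criterion}
Let $H_1,H_2$ be orthogonal hyperbolic pairs with $H_2\subset Q(H_1)$. Then $Q(H_1)=Q(H_2)$. If this space is $V$, then $\Gamma$ is arithmetic.
\end{lemma}
\begin{proof}
Write $H_i=(e_i,e_{-i})$ with $\la e_i,e_{-i}\ra=1$. The hypothesis says that $\lambda e_{\pm1}\wedge e_{\pm2}\in\Ncal$ for all $\lambda$ and all signs, so it is symmetric. Let $v\in Q(H_1)$ be orthogonal to $H_1$ and $H_2$. The operators $e_2\wedge e_{-1}$ and $\lambda e_1\wedge v$ lie in $\Ncal$ and lower the flag
\[
0\subset Ke_2\subset Ke_1+Ke_2\subset(Ke_1+Ke_2)^\perp\subset e_2^\perp\subset V .
\]
Their bracket is $\lambda e_2\wedge v$, which therefore lies in $\Ncal$. The same holds with $e_{-2}$ in place of $e_2$. So $Q(H_1)\subset Q(H_2)$, and equality follows by symmetry.

Suppose $Q(H_1)=V$. The operators $e_1\wedge v$ with $v\in H_1^\perp$ and their brackets span the Lie algebra of the unipotent radical of the stabilizer of $Ke_1$ in $\SU(V)$. So $\Gamma$ contains a subgroup of finite index in the integral points of that radical, and likewise for $Ke_{-1}$. The group $\SU(V)$ has rank at least two over the real subfield of $K$, and the quoted theorem applies. Finally, determinants of elements of $\Gamma$ are roots of unity in $K$, so $\Gamma\cap\SU(V)$ has finite index in $\Gamma$.
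\end{proof}

We will apply this to $V=V_n$. The mapping classes which admit normalized lifts to $W$ for all numbers of points up to $n$ form a normal subgroup of finite index, and it preserves a lattice in $V_n$. \emph{From now on, $\Gamma$ is the image in $\Un(V_n)$ of those among them which act trivially on $V_1,\dots,V_{n-1}$.} Every lift of every mapping class normalizes $\Gamma$. Both theorems follow once $\Gamma$ is shown to be arithmetic.

\section{The planar case}

\subsection{A rectangle with charged holes}
Let $P$ be a rectangle divided into vertical strips, with a small round hole at the center of each strip. We assign a root of unity $x_i\in K$, the \emph{charge}, to the $i$th hole. Let $L_x$ be the rank one system on $C_k(P)$ in which a half twist acts by $\tau$ and a loop around the $i$th hole by $x_i$.

Let $I^-$ consist of an interval along the bottom edge and a short interval at the bottom of each hole, and let $I^+$ be its mirror image. As a spine for $I^-$ we take in each strip a vertical segment from the bottom edge to the hole, and an arc from the bottom edge around the hole and back. We call the resulting arc products \emph{lower products} and their mirror images \emph{upper products}. Put
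\[
N_k(x):=M_k(P,I^-)\big/M_k(P,I^+)^\perp ,
\]
with coefficients in $L_x$. By Lemma \ref{lem:arcs}, an operator on $N_k(x)$ is determined by its coefficients between lower and upper products.

The group $\Mod(P)$ of mapping classes which fix all of $\p P$ acts on $N_k(x)$ through normalized lifts. If all charges are equal, then so do the mapping classes which permute the holes by translations.

An \emph{interval} is a set of consecutive holes, and its charge is the product of their charges. A \emph{cluster} is an interval of charge $1$. We identify a cluster with a thin rectangle around its holes, chosen so that outside it the arcs of lower and upper products in its strips are vertical.

Suppose that finitely many disjoint clusters are given. Let $\ell_i$ be a curve just outside the $i$th one. Let $\alpha_i$ and $\alpha_i^+$ be vertical segments joining this cluster to the bottom and to the top edge. For a set $J$ of clusters we write $\ell_J,\alpha_J,\alpha_J^+$ for the products over $J$, each with a chosen nonzero flat section. The classes $\ell_J$ of a given degree are isotropic and mutually orthogonal.

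If we replace the clusters by disks, then $L_x$ extends over the new configuration space. An isotopy which moves these disks around and returns them to their places defines a mapping class of $P$, called a \emph{slide}. Away from the clusters, its normalized lift is parallel transport along the isotopy. Therefore:
\begin{equation}\label{eq:slide}
\parbox{0.8\textwidth}{\emph{A slide multiplies $\ell_J$ by the monodromy of the braid traced out by the clusters in $J$.}}
\end{equation}

\subsection{Brunnian mapping classes}
Let $D_k$ be the rectangle with $2k$ holes. An element $\beta\in\Mod(D_k)$ is \emph{Brunnian} if it becomes trivial whenever one of the holes is filled with a disk. Given $2k$ disjoint clusters in $P$, take the union of their strips with a thin band along the top edge, and remove the clusters. This is a copy of $D_k$, so $\beta$ defines an element of $\Mod(P)$. For a set $J$ of $k$ of these clusters, let $J'$ denote its complement.

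\begin{lemma}\label{lem:brunnian}
A Brunnian $\beta\in\Mod(D_k)$ acts trivially on $N_j(x)$ for $j<k$. On $N_k(x)$ it acts as
\[
1+\textstyle\sum_{|J|=k}c_J\,\ell_{J'}\ell_J^*
\]
with $c_J\in K$. Whether $c_J$ vanishes depends only on $\beta$, $J$ and $\tau$.
\end{lemma}
\begin{proof}
Let $b$ be a lower and $b'$ an upper product, each of $j\le k$ arcs. Suppose that some cluster is entered by neither. Replace it by a disk. The local system extends, the intersection numbers of $b$ and $\beta b$ with $b'$ do not change, and $\beta$ becomes isotopic to the identity relative to the boundary. So $\la\beta b,b'\ra=\la b,b'\ra$.

For $j<k$ such a cluster always exists. For $j=k$ the sum in the statement also vanishes on such a pair. Indeed, $\la b,\ell_J\ra\la\ell_{J'},b'\ra\ne0$ requires $b$ to enter every cluster of $J$ and $b'$ every cluster of $J'$.

In the remaining case, $b$ has one arc in each cluster of some $J$ and $b'$ has one in each cluster of $J'$. Then $\la b,b'\ra=0$, and $\beta b$ meets $b'$ only outside the clusters. There $b$ is a sum of products of vertical segments. Each of these can be slid onto $\alpha_J$ while its ends stay away from $b'$. So $b$ may be replaced by a multiple of $\alpha_J$, and the factor is $\la b,\ell_J\ra/\la\alpha_J,\ell_J\ra$. The same applies to $b'$. The formula thus holds with
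\[
c_J=\frac{\la\beta\alpha_J,\alpha^+_{J'}\ra}{\la\alpha_J,\ell_J\ra\la\ell_{J'},\alpha^+_{J'}\ra}.
\]
The numerator is computed inside $D_k$, where the local system depends only on $\tau$.
\end{proof}

\begin{lemma}\label{lem:nonzero}
For every $k\ge1$ and every $J$ there is a Brunnian $\beta\in\Mod(D_k)$ with $c_J\ne0$.
\end{lemma}
\begin{proof}
We may take $P=D_k$ with all charges $1$, so that each hole is a cluster. A braid which permutes the holes permutes the $\ell_J$ up to scalars, and conjugation by it preserves the Brunnian property. It is therefore enough to find a Brunnian element which acts nontrivially on $N_k$.

For $k=1$, let $\gamma$ be the twist about the outer boundary times the inverses of the twists about the two holes. It is Brunnian, and $\gamma\alpha_2$ crosses $\alpha_1^+$ once. So $\gamma\alpha_2=\alpha_2+c'\ell_1$ with $c'\ne0$.

Suppose $\beta\in\Mod(D_k)$ is Brunnian and $\beta\alpha_J=\alpha_J+c\ell_{J'}$ with $c\ne0$ and $J=\{1,\dots,k\}$. In $D_{k+1}$, let $\beta$ act on the first $2k$ strips, and let $\gamma$ act on the last two, whose holes we call $a$ and $b$. The pairing is multiplicative across the vertical line which separates these two parts. We may therefore multiply an identity that holds on one side by a class on the other.

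Let $A$ be the twist about a round curve enclosing the holes $2k$ and $a$. This curve misses the four classes
\[
\alpha_J\times\alpha_b,\qquad \alpha_J\times\ell_a,\qquad \ell_{J'}\times\alpha_b,\qquad \ell_{J'}\times\ell_a .
\]
For the first three it encloses at most one point, so $A$ fixes them. For the last it encloses two points, so $A$ multiplies it by $\tau^{\pm2}$. With $\gamma':=A\gamma A^{-1}$ we obtain
\begin{align*}
\beta\gamma'(\alpha_J\times\alpha_b)&=\alpha_J\times(\alpha_b+c'\ell_a)+c\,\ell_{J'}\times(\alpha_b+c'\ell_a),\\
\gamma'\beta(\alpha_J\times\alpha_b)&=\alpha_J\times(\alpha_b+c'\ell_a)+c\,\ell_{J'}\times(\alpha_b+\tau^{\pm2}c'\ell_a).
\end{align*}
The difference is $cc'(1-\tau^{\pm2})\,\ell_{J'}\times\ell_a$, which pairs nontrivially with $\alpha^+_{J'}\times\alpha_a^+$. Hence $[\beta,\gamma']$ acts nontrivially on $N_{k+1}$. It is Brunnian, since filling one of the first $2k$ holes kills $\beta$ and filling one of the last two kills $\gamma'$.
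\end{proof}

\subsection{Elements of rank two}
We next remove all but two terms of the sum.

\begin{proposition}\label{prop:ranktwo}
Let $2n$ disjoint intervals be divided into two sets $J$ and $J'$ of size $n$. There is $\varphi\in\Mod(P)$ with the following property. For every $x$ for which these intervals are clusters, $\varphi$ acts trivially on $N_k(x)$ for $k<n$, and it acts on $N_n(x)$ as
\[
1+c\,\ell_{J'}\ell_J^*+c'\,\ell_J\ell_{J'}^*\qquad\text{with } c\ne0 .
\]
\end{proposition}
\begin{proof}
Start with $\beta$ as in Lemma \ref{lem:nonzero}. Let $s$ slide the $i$th cluster once around the $j$th one and around nothing else. By \eqref{eq:slide}, conjugation by $s$ fixes $\ell_{I'}\ell_I^*$ if $I$ contains exactly one of $i,j$, and otherwise multiplies it by $\tau^{\pm2}$. The product of any two of these operators is zero. So passing from $\beta$ to $[s,\beta]$ deletes the terms of the first kind and multiplies the others by nonzero scalars. Do this in turn for all pairs $\{i,j\}$ contained in $J$ or in $J'$. Only $I=J$ and $I=J'$ survive.
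\end{proof}

Call two clusters \emph{dual} if they overlap, neither contains the other, and their intersection has a charge $y\ne1$. Their curves cross twice with opposite signs, so their twisted intersection number is a nonzero multiple of $1-y$.

A \emph{site} consists of $n$ dual pairs whose unions are pairwise disjoint. Choosing one cluster from each pair gives a \emph{torus of the site}. The opposite choice gives its \emph{dual torus}, and the two form a hyperbolic pair. Tori of disjoint sites are orthogonal.

\begin{corollary}\label{cor:root}
Let $u,v$ be tori of two disjoint sites. Assume one of the following.
\begin{enumerate}
\item[(a)] The charge of each hole in these sites generates $K$.
\item[(b)] We have $n\ge2$, all charges equal $q$, all clusters of the sites have $d$ holes, and permutations of the holes are allowed.
\end{enumerate}
Then for every $\lambda\in K$ there are an integer $p>0$ and a mapping class which acts trivially on $N_k(x)$ for $k<n$ and acts as $1+p\lambda u\wedge v$ on $N_n(x)$.
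\end{corollary}
\begin{proof}
Proposition \ref{prop:ranktwo} gives an element acting as $1+cuv^*+c'vu^*$ with $c\ne0$. It must preserve the orthogonality of the two dual tori, and this forces $c'=-\bar c$. So it acts as $1+cu\wedge v$.

The scalars $c$ that can be realized form an additive group. By \eqref{eq:slide}, conjugating by a slide of a cluster of $u$ around an unused hole of its site multiplies $c$ by the charge of that hole. In case (b), conjugating by an exchange of two clusters of $u$ likewise multiplies $c$ by $\pm\tau$. So this group spans $K$ over $\QQ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:planar}]
Take $P$ with $m$ holes of charge $q$. Any $d+1$ consecutive holes contain a dual pair of clusters with $d$ holes each. Since $m>2n(d+1)$, there are two sites with at least one hole between them. Let $H_1,H_2\subset V_n$ be hyperbolic pairs of tori of these sites. By Corollary \ref{cor:root} and Lemma \ref{lem:criterion} we have $Q(H_1)=Q(H_2)=:Q$.

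A standard generator of $B_m$ is supported away from one of the two sites. It fixes the two lines of the corresponding pair and hence preserves $Q$. So $Q$ is $B_m$-invariant. All tori of Example \ref{ex:tori} are equivalent under $B_m$ up to scalars, so $Q=V_n$. Lemma \ref{lem:criterion} shows that $\Gamma$ is arithmetic.
\end{proof}

\section{The surface case}
In this section we are in case (S), with $g\ge8(n+1)^2$. We write $\mu_r$ for the group of $r$th roots of unity. It is generated by $q$, and $K=\QQ(q)$.

\subsection{A planar subsurface and its sectors}
Let $P$ be the rectangle with $g+1$ holes. Extend it upward, and make a second hole in the extension of each of the first $g-1$ strips. Join the two holes of each of these strips by a tube, and join the holes $g$ and $g+1$ by a tube. After adding a collar we obtain $\Sigma$. If we count the last two strips as one, then each of the $g$ strips is a piece.

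The loops around the first $g$ holes have commuting monodromies, and each joint eigenvalue in $\mu_r^g$ occurs once. So the restriction of $W$ to $C_n(P)$ is the orthogonal sum of the systems $L_x$ with
\[
x\in\Xcal:=\{x\in\mu_r^{g+1}:\ x_gx_{g+1}=q\}.
\]
We call these summands \emph{sectors}. More generally, if $n-k$ points are kept fixed outside $P$, then $W$ restricts on $C_k(P)$ to an orthogonal sum of systems $L_x$ with $x\in\mu_r^{g+1}$.

Let $x^0\in\Xcal$ be the sector whose first $g$ charges are alternately $q$ and $q^{-1}$. Among these holes, every interval of even length is a cluster for $x^0$. It is dual to the cluster formed by its last hole and the next one.

We fix three \emph{reference sites} for $x^0$. Each consists of $n$ consecutive triples of holes, and we leave one hole between successive sites. They give orthogonal hyperbolic pairs of tori $H_i=(e_i,e_{-i})$ for $i=1,2,3$. To their right we mark $2n+1$ disjoint intervals of $4n-1$ holes each, called \emph{blocks}. Altogether this uses $8n^2+11n+1<g$ holes.

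\subsection{Twists which act trivially}
Let $R$ be the set of $y\in\mu_r$ such that $(y\tau^s)^2=1$ for some $0\le s\le2n-2$. It contains $1$, and it has at most $2n-1$ elements because $r$ is odd.

\begin{lemma}\label{lem:twist}
Let $x\in\mu_r^{g+1}$, and let $c$ be the curve around an interval whose charge $y$ is not in $R$. Then $T_c^r$ acts trivially on $N_k(x)$ for all $k\le n$, where $T_c$ is the Dehn twist about $c$.
\end{lemma}
\begin{proof}
Put $U=P^\circ\cup I^-$. Stratify the configurations in $U$ which meet $c$ by the number $j\ge1$ of points on $c$ and the number $i$ of points inside $c$. Each stratum is a product with a factor $C_j(c)$. This factor is a manifold homotopy equivalent to a circle, whose generating loop moves each point to the next.

The monodromy of that loop is $y\tau^{2i+j-1}$. It differs from $\pm1$, since $2i+j-1\le2n-2$. So the closed support homology of $C_j(c)$ vanishes, whatever its orientation character, and the same holds for each stratum. By duality, $M_k(P,I^-)$ is spanned by relative cycles in $C_k(U\ssm c)$.

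On such a cycle with $i$ points inside $c$, the twist acts by the scalar $(y^i\tau^{i(i-1)})^{\pm1}$. This lies in $\mu_r$.
\end{proof}

\subsection{Isolating a sector}

\begin{proposition}\label{prop:isolate}
Let $a,b\in\{\pm1,\pm2,\pm3\}$ with $|a|\ne|b|$, and let $\lambda\in K$. There are an integer $p>0$ and a commutator $f\in\Mod(P)$ which acts
\begin{enumerate}
\item[(i)] as $1+p\lambda e_a\wedge e_b$ on $N_n(x^0)$;
\item[(ii)] trivially on $N_n(x)$ for all $x\in\Xcal\ssm\{x^0\}$;
\item[(iii)] trivially on $N_k(x)$ for all $k<n$ and all $x\in\mu_r^{g+1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Call a normal subgroup of $\Mod(P)$ \emph{large} if one of its elements acts on $N_n(x^0)$ as $1+ce_1\wedge e_2$ with $c\ne0$. By \eqref{eq:comm}, taking a commutator with an element from Corollary \ref{cor:root} replaces either of the two tori by a torus of the remaining reference site. In doing so we can multiply $c$ by a positive integer multiple of any prescribed element of $K$. So a large subgroup contains commutators satisfying (i) for all $a,b,\lambda$.

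The intersection of two large subgroups is large. Indeed, take an element of type $e_1\wedge e_3$ in the first and one of type $e_{-3}\wedge e_2$ in the second, and form their commutator. It is therefore enough to show, for each of the finitely many modules $N_k(x)$ in (ii) and (iii), that the kernel $\Lambda$ of the action on it is large.

In a given block, let $y_j$ be the $x$-charge of the first $2j$ holes, for $0\le j\le2n-1$. Thus $y_0=1$. We distinguish two cases.

\smallskip
\emph{Case 1: in some block, some $y_j$ is not in $R$.} Let $c$ surround these $2j$ holes. Then $T:=T_c^r$ lies in $\Lambda$ by Lemma \ref{lem:twist}.

We now compute in the sector $x^0$. There $c$ surrounds a cluster, which has a dual in the same block, with curve $c'$. Complete this pair to a site by dual pairs $(\ell_i,\ell_i')$, $2\le i\le n$, taken from other blocks. Put
\[
u:=c'\times\ell_2\times\cdots\times\ell_n,\qquad v:=c'\times\ell'_2\times\cdots\times\ell'_n .
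\]
Then $\la v,u\ra=0$, since $c'$ can be pushed off itself. The twist moves only the first factor of $u$. By the Picard--Lefschetz formula for one point, $T$ adds to $c'$ a nonzero multiple of $c$. Hence $\la v,Tu\ra\ne0$. Also $Te_1=e_1$.

By Corollary \ref{cor:root}, there are $f_1,f_2\in\Mod(P)$ which act as $1+p_1e_1\wedge u$ and $1+p_2v\wedge e_2$. These two operators commute. So the element $[[T,f_1],f_2]$ of $\Lambda$ acts as $[Tf_1T^{-1},f_2]$ does. By \eqref{eq:comm} this is $1+p_1p_2\la v,Tu\ra e_1\wedge e_2$, and $\Lambda$ is large.

\smallskip
\emph{Case 2: in every block, all $y_j$ are in $R$.} In each block two of these $2n$ numbers coincide. So each block contains an interval which is a cluster for both $x$ and $x^0$, and which has a dual for $x^0$ in the same block.

If $k=n$, choose a hole $h$ with $x_h\ne x^0_h$ and discard a block so that $h$ lies in none of the other $2n$. If $k<n$, discard any block. The remaining clusters and their duals make up two sites for $x^0$. Let $u=\ell_J$ and $v=\ell_{J'}$ be the tori formed by the common clusters, and let $\varphi$ be given by Proposition \ref{prop:ranktwo}. As in Corollary \ref{cor:root}, it acts on $N_n(x^0)$ as $1+cu\wedge v$ with $c\ne0$. If $k<n$, then $\varphi\in\Lambda$.

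If $k=n$, let $s$ slide one cluster of $J$ once around $h$ and then $l$ times around the last two holes, where $q^lx_h=1$. These two holes have total charge $q$ in both sectors. By \eqref{eq:slide}, $s$ fixes $\ell_J$ and $\ell_{J'}$ in the sector $x$. In the sector $x^0$ it fixes $v$ and multiplies $u$ by $x_h^0/x_h\ne1$. So $[s,\varphi]$ lies in $\Lambda$ and acts on $N_n(x^0)$ as $1+(x^0_h/x_h-1)cu\wedge v$.

Either way, $\Lambda$ contains a nontrivial element of type $u\wedge v$. Let $u',v'$ be the dual tori. Take its commutator with an element of type $v'\wedge e_2$, and then with one of type $e_1\wedge u'$. By \eqref{eq:comm}, the result shows that $\Lambda$ is large.
\end{proof}

\subsection{Returning to the surface}
The curves of a reference torus have linearly independent classes in $H_1(\Sigma)$. With their sections in the sector $x^0$, the $e_a$ are therefore tori in the sense of Example \ref{ex:tori}.

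\begin{lemma}\label{lem:glue}
For $|a|\ne|b|$ and all $\lambda\in K$, the operator $\lambda e_a\wedge e_b$ on $V_n$ belongs to $\Ncal$.
\end{lemma}
\begin{proof}
Extend the element $f$ of Proposition \ref{prop:isolate} to $\Sigma$ by the identity. A power of $f$ has a normalized lift to $W$. Over a configuration fixed by $f$, this lift acts by an element of the finite monodromy group. After passing to a further power, which only changes $p$, we may assume that it is the identity over $C_n(\Sigma\ssm P^\circ)$. For every fixed configuration outside $P$ it then induces the normalized lift over $C_k(P)$.

Choose two disjoint intervals in $\p\Sigma$, and let $z$ and $z'$ be arc products ending on the first and on the second. After isotopies, $z$ crosses $\p P$ only in $I^-$ and $z'$ only in $I^+$. Sort the common configurations of $fz$ and $z'$ by their part $\xi$ outside $P$. If $\xi$ has $n-k$ points, then it uses $n-k$ arcs of $z$. The traces on $P$ of the other $k$ arcs define a class $z_\xi\in M_k(P,I^-)$, with coefficients in a sum of systems $L_x$. Define $z'_\xi$ likewise. Then
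\[
\la fz,z'\ra-\la z,z'\ra=\textstyle\sum_\xi\epsilon_\xi\,\la(f-1)z_\xi,z'_\xi\ra ,
\]
where the scalars $\epsilon_\xi$ account for orientations and for our normalization of the pairing, and $\epsilon_\emptyset=1$.

By (iii), only $\xi=\emptyset$ contributes. By (ii), only the sector $x^0$ does. Since $e_a$ and $e_b$ lie in $C_n(P)$, property (i) shows that the sum equals $\la(p\lambda e_a\wedge e_b)z,z'\ra$. By Lemma \ref{lem:arcs} this identity extends to all $z,z'\in H_n(C_n(\Sigma);W)$. So $f$ acts on $V_n$ as $1+p\lambda e_a\wedge e_b$. The same computation with fewer points shows that a power of $f$ acts trivially on $V_1,\dots,V_{n-1}$.
\end{proof}

To pass between sectors we need slides through the tubes. Let $\ell\subset\Sigma$ be a nonseparating curve. Cut $\Sigma$ along it and let $\ell^+$ be one of the two new boundary circles. Over the configuration space of the cut surface, $W$ splits according to the monodromy around $\ell^+$. The $r$ summands have rank $r^{g-1}$ and are absolutely irreducible and pairwise nonisomorphic.

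Let $W'$ be the summand on which this monodromy is trivial. It extends over the surface obtained by capping $\ell^+$ with a disk. Sliding the cap along a loop $\gamma$ defines a mapping class of $\Sigma$. By Schur's lemma, one of its lifts restricts on $W'$ to parallel transport along the isotopy. For this lift:
\begin{equation}\label{eq:slide2}
\parbox{0.8\textwidth}{\emph{A torus with a section in $W'$ whose curves miss $\ell$ and $\gamma$ is fixed. If instead one of its curves is $\ell^+$ and the others miss $\gamma$, then its section is multiplied by the monodromy of $\gamma$.}}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
By Lemmas \ref{lem:glue} and \ref{lem:criterion} we have $Q(H_1)=Q(H_2)=Q(H_3)=:Q$. We must show that $Q=V_n$.

Let $W^{12}$ be the sum of the sectors which agree with $x^0$ at the holes of the first two reference sites. We claim that $Q$ contains the torus underlying $e_2$ with any section in $W^{12}$, and likewise for $e_{-2}$.

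Let $\ell$ be a curve of $e_2$ and let $\ell^+$ be its outer side. For a strip $j$ outside these two sites, slide $\ell^+$ along a loop which passes once through the $j$th tube and through no other, and which misses the first site and the other curves of $e_2$. By \eqref{eq:slide2} this slide fixes $e_1$ and $e_{-1}$, so it preserves $Q$. The monodromy of the loop takes a sector $x$ to the sector in which $x_j$ is multiplied by $q^{\pm1}$ and the other charges among the first $g$ are unchanged. Repeated slides reach every sector of $W^{12}$. The same argument applies to $e_{-2}$, and the claim follows.

The group $\Mod(\Sigma)$ is generated by Dehn twists about curves each of which lies in two adjacent strips, for instance by the Humphries generators \cite[\S4.4]{fm}. Such a twist $t$ misses the strips of two reference sites. By symmetry we may assume that these are the first two. We may also assume that its support misses a band along the bottom of $P$ which joins them.

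Consider the union of this band with the parts of $P$ in the strips of the two sites. Over its configuration space a lift of $t$ is an automorphism of $W$, so it preserves the isotypic summand $W^{12}$. By the claim, $tH_2\subset Q$. The pair $tH_2$ is orthogonal to $H_1$, and Lemma \ref{lem:criterion} gives
\[
tQ=Q(tH_2)=Q(H_1)=Q .
\]
So $Q$ is invariant under $\Mod(\Sigma)$.

The complement of the curves of $e_1$ is connected of genus $g-n$, and the loops of one point in it act irreducibly on the flat sections over this torus. By \eqref{eq:slide2}, $Q$ contains this torus with all its sections. Any two systems of $n$ disjoint curves with connected complement are equivalent under $\Mod(\Sigma)$. Hence $Q=V_n$, and $\Gamma$ is arithmetic.
\end{proof}

\section{The span of the tori}
In this section we prove Proposition \ref{prop:span}, and we assume its hypotheses.

\subsection{One moving point}
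A \emph{barbell} consists of the boundaries of two disjoint pieces and an embedded arc joining them. A \emph{lasso} consists of the boundary of a piece and an embedded arc joining it to a point of $\p\Sigma$, called its \emph{foot}. Since $q\ne1$, a flat section over the arc extends uniquely to a twisted cycle on the barbell, or to a relative cycle on the lasso.

Call a curve in a connected subsurface $S\subset\Sigma$ \emph{good} if it bounds a disk in $S$ with $d$ punctures in case (P), or does not separate $S$ in case (S).

\begin{lemma}\label{lem:onepoint}
Suppose that $S$ contains four disjoint pieces, and in case (P) at least $d+1$ punctures. Let $L$ be a subsystem of the local system on $S$ obtained from $W$ by fixing $n-1$ points outside $S$. Then $H_1(S;L)$ is spanned by cycles carried by good curves.
\end{lemma}
\begin{proof}
We first show that barbells span. A linear form on $H_1(S;L)$ is given by a torsor under the dual system. The torsor has a unique flat section over the boundary of every piece. If the form vanishes on barbells, then these sections match along every embedded arc between two disjoint pieces.

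Let $T_1,\dots,T_4$ be disjoint pieces. The fundamental group of the complement of $T_1^\circ\cup T_2^\circ$ is generated by $\p T_1$ and by loops made of two embedded arcs from $T_1$ to $T_2$. So the torsor has a flat section over this complement. It has one over the complement of $T_3^\circ\cup T_4^\circ$ as well. The two agree on $\p T_1$, hence on the connected overlap. So the torsor is trivial.

It remains to express a barbell by good curves. In case (P), take loops $y,y'$ around its two punctures and a loop $z$ around $d-1$ other punctures, with a common base point on the arc and disjoint tails. Then $yz$ and $y'z$ are represented by good curves. The difference of the cycles which they carry is a nonzero multiple of the barbell cycle.

In case (S) we work in a neighborhood $G$ of the two pieces $T_1,T_2$ and the arc. There $L$ is a multiple of the Schr\"odinger system $W_1\otimes W_2$ of genus two, and we may assume it equals that system. Let $\Pi$ be the pair of pants $G\ssm(T_1^\circ\cup T_2^\circ)$. As $q\ne1$, Mayer--Vietoris gives
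\[
H_1(G)=H_1(T_1)\oplus H_1(\Pi)\oplus H_1(T_2),
\]
and the barbell identifies $H_1(\Pi)$ with $W_1\otimes W_2$. The span $Z$ of the cycles on nonseparating curves is invariant under $\Mod(G)$. The twist about $\p T_i$ acts by $q^{\pm1}$ on $H_1(T_i)$ and trivially on the other two summands. So $Z$ contains the $\Pi$-components of its elements.

Take a band sum of nonseparating loops $a_1\subset T_1$ and $a_2\subset T_2$. It carries the section $w_1\otimes w_2$ whenever $w_1,w_2$ are eigenvectors of $a_1,a_2$ with eigenvalues $y,y^{-1}$. Intersecting with an arc which separates $T_1$ from $T_2$ shows that its $\Pi$-component is a nonzero multiple of $(1-y)w_1\otimes w_2$. So $Z$ contains $r-1$ such vectors $w_1\otimes w_2$.

The group $\Mod(T_i)$ acts on $W_i$ by the Weil representation. Since $r$ is prime, this is the sum of an even and an odd irreducible part, of different dimensions. The parity involution fixes just one eigenline of $a_i$. As $r-1>2$, for one of our vectors both $w_1$ and $w_2$ have nonzero even and odd components. This vector generates $W_1\otimes W_2$ under $\Mod(T_1)\times\Mod(T_2)$. Hence $H_1(\Pi)\subset Z$.
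\end{proof}

\subsection{Removing lassos}

\begin{proof}[Proof of Proposition \ref{prop:span}]
The radical of $H_n(C_n(\Sigma);W)$ is the kernel of its map to $B:=H_n^{cl}(C_n(\Sigma^\circ);W)$. Consider products of $i$ curves as in Example \ref{ex:tori} and $n-i$ lassos. We require them to be disjoint, together with the disks and pieces they enclose. Such a product defines a class in $B$ once a flat section is given over the product of its curves and feet.

Let $F_j\subset B$ be the span of these classes with $i\ge j$. It is invariant under $\Mod(\Sigma)$. For the first assertion it suffices to show that $F_0$ contains the image of $H_n(C_n(\Sigma);W)$, and that $F_j=F_{j+1}$ for $j<n$.

The class of a product is linear in each factor, in the following sense. Let $S$ be a component of the complement of the other factors and of the disks and pieces they enclose. Let $L$ be the system on $S$ of those vectors which extend flatly along the curves among these factors. Then the cross product is a linear map $H_1(S,S\cap\p\Sigma;L)\to B$.

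Apply Lemma \ref{lem:arcs} with $I$ a single interval and with a spine each of whose arcs lies in one summand of the boundary connected sum. An arc product then leaves at least $m-n$ pieces untouched, all in one component of its complement. Order its arcs so that each lies in the component of the complement of the later ones which contains these pieces.

We replace the arcs in this order. In the relevant surface $S$, an arc is homologous to a sum of two lassos at its ends and an absolute cycle. By Lemma \ref{lem:onepoint} the latter is a sum of cycles on good curves. Removing a lasso or a good curve, with what it encloses, leaves $S$ connected. It uses up at most $d$ pieces in case (P) and one in case (S), so the lemma applies at every step. Thus every arc product lies in $F_0$.

Now let $j<n$ and put $k=n-j$. Draw $\Sigma$ as a rectangle with a row of small round disks, each containing a piece or one of $j$ given curves with what it encloses. (In case (S) each of these curves lies in a piece.) Let $\Sigma_0$ be the planar complement of the disks, and fix $k$ feet on the bottom edge. Write $X(\Lambda,w)$ for the product of the $j$ curves with a system $\Lambda$ of lassos at these feet, where $w$ is the section.

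Call $\Lambda$ \emph{straight} if it runs along straight segments to the bottoms of an increasing sequence of free pieces. Every generator of $F_j$ with exactly $j$ curves is a translate under $\Mod(\Sigma)$ of a straight one. By Lemma \ref{lem:onepoint}, changing one lasso while keeping its foot changes $X(\Lambda,w)$ by an element of $F_{j+1}$. So all straight systems give the same class modulo $F_{j+1}$.

The group $\Mod(\Sigma_0)$ is generated by twists about curves which enclose one or two disks and pass above the others. Each of these fixes some straight system. Since $fX(\Lambda,w)=X(f\Lambda,fw)$, induction on word length gives
\[
X(f\Lambda,w)\equiv X(\Lambda,w)\pmod{F_{j+1}}
\]
for all $f\in\Mod(\Sigma_0)$, all straight $\Lambda$ and all $w$.

Take for $f$ the twist about $\p\Sigma$. Sliding the feet once around the boundary is a proper isotopy from $f\Lambda$ to $\Lambda$. During this isotopy each foot encircles the $m$ pieces and the $j$ other points, and the feet make a full twist. The monodromy is $q^{mk}\tau^{2jk+k(k-1)}=\theta_k$ or its inverse. So $X(f\Lambda,w)=\theta_k^{\pm1}X(\Lambda,w)$ in $B$. As $\theta_k\ne1$, we get $X(\Lambda,w)\in F_{j+1}$. This proves the first assertion.

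For the second, regard $\Sigma^\circ$ as a punctured algebraic curve. Its ordered configuration space has a normal crossing compactification whose boundary divisors correspond to $k\ge2$ points colliding, or to $k\ge1$ points approaching a puncture. The monodromies around these divisors are the scalars listed in the proposition or their inverses. If none is $1$, then extension by zero agrees with the derived direct image. So cohomology with and without compact support agree. Taking invariants under the symmetric group shows that the intersection form is nondegenerate.
\end{proof}

\section{The Johnson filtration and closed surfaces}

\begin{proof}[Proof of Corollary \ref{cor:johnson}]
The image of $\Mod(\Sigma)$ is an irreducible lattice of higher rank. By Margulis' normal subgroup theorem \cite{ma}, each of its normal subgroups is finite or has finite index.

The group $\Mod(P)$ is generated by twists about curves whose homology classes are mutually orthogonal, so it acts on $H_1(\Sigma)$ through an abelian group. The commutators of Proposition \ref{prop:isolate} therefore lie in the Torelli group. For $\lambda\ne0$ they act with infinite order, by the proof of Lemma \ref{lem:glue}. So the Torelli group has an image of finite index.

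The quotient of the Torelli group by $J^k\Mod(\Sigma)$ is nilpotent, and our lattice is not virtually nilpotent. Hence the image of $J^k\Mod(\Sigma)$ is infinite, and it has finite index.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Write $X$ as the union of $\Sigma$ and a disk. The kernel of the surjection $\pi_1C_n(\Sigma)\to\pi_1C_n(X)$ is normally generated by the loop of one point along $\p\Sigma$. Its monodromy is $q^{g+n-1}=1$, so $W$ extends to $C_n(X)$.

The inclusion preserves intersection numbers, and every torus of $X$ can be isotoped into $\Sigma$. So $V_n$ is also the span of the tori in $H_n(C_n(X);W)$ modulo its radical. If a mapping class of $\Sigma$ is isotopic to the identity on $X$, then by Schur's lemma its lifts are scalar multiples of parallel transport along the isotopy. It therefore acts on $V_n$ by a scalar.

Thus the projective representation factors through the surjection $\Mod(\Sigma)\to\Mod(X)$, and Theorem \ref{thm:surface} applies. For $g\ge72$, choose $n\in\{1,2\}$ so that $g+n-1$ is odd, and take $r=g+n-1$.
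\end{proof}

\end{document}
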